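\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\medskip\noindent\textbf{Proof.}}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbf{R}}
\newcommand{\nr}[2]{\|#1\|_{#2}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rr}{\widetilde\rho}
\newcommand{\acc}{\|\sqrt\rho\,\dot u\|_2}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\title{Global regularity and vortex-like asymptotic profiles for large
isentropic compressible flows with stiff pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smooth planar flows of a viscous incompressible fluid stay smooth, whatever
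their size. We prove the same for the isentropic compressible Navier--Stokes
equations with \emph{constant} viscosities, provided the pressure law $P$ is
stiff enough at high density. Under a mild monotonicity assumption, it suffices
that $\ln\ln P$ be non-integrable near a maximal density, or that it grow faster
than $\sqrt\rho$. No smallness or symmetry is required. For $P=\rho^\gamma$ the
argument gives global regularity up to energies of order $(\ln\gamma)^2$. As a
consequence, the vortex-like profiles found by Rodrigues near equilibrium also
describe these large flows in the energy norm.
\end{abstract}

\noindent{\bf Mathematics subject classification.} 35Q30, 76N10, 35B65, 35B40.

\medskip\noindent{\bf Keywords.} Isentropic compressible Navier--Stokes
equations, large data, global classical solutions, singular pressure, long-time
asymptotic profiles, vortex.

\section*{Introduction}

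This paper deals with the global existence and the long-time behaviour of smooth
viscous flows in the plane, far from equilibrium. The density $\rho(t,x)>0$ and
the velocity $u(t,x)\in\R^2$ obey
\begin{equation}\label{NS}
\left.\begin{array}{rcl}
\partial_t\rho+\dv(\rho u)&=&0\\[1ex]
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)
&=&\mu\,\triangle u+(\mu+\lambda)\,\nabla\dv u
\end{array}\quad\right\}
\end{equation}
and tend at infinity to a state of rest $(\rho_\star,0)$ with $\rho_\star>0$. The
Lam\'e coefficients are constant and satisfy $\mu>0$ and $\nu=\lambda+2\mu>0$.

For homogeneous incompressible flows the picture is complete. Solutions are
global, and those with finite energy and well-localised vorticity behave in the
long run like a viscous dipole, however large they are \cite{GW1,GW2}. Building
on the work of Hoff and Zumbrun \cite{HZ}, Rodrigues \cite{Ro} showed that the
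same dipoles describe the divergence-free part of solutions of \eqref{NS}, but
only near equilibrium. This restriction is inherited from the existence theory
\cite{MN,Ka}. To lift it one must first answer a more basic question: do large
planar compressible flows remain smooth?

Let us recall what is known. Large data generate global weak solutions
\cite{Li,FNP}, also for pressure laws that blow up at a finite density (see
\cite{FLN} and references therein). Better solutions exist when the energy, or a
scaling-invariant substitute for it, is small \cite{Ho,LX,LS,XZ}. In the plane,
regularity persists as long as the density stays bounded \cite{De,SZ}, so the
whole difficulty is to bound the density. For general large data this has been
achieved through assumptions on the \emph{viscosity}. Vaigant and Kazhikhov
\cite{VK} took $\lambda=\rho^\beta$ with $\beta>3$. The range was extended to
$\beta>4/3$ in \cite{HL}, and the case $\beta=1$ was reached very recently
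\cite{FHL,LLY}. Danchin and Mucha \cite{DM} took $\lambda$ constant but large in
terms of the data. There are also results for radial flows with degenerate
viscosities, such as \cite{CZZ}. For fixed constant viscosities we know of no
pressure law for which all smooth planar flows have been shown to stay smooth.
In dimension three, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} have
constructed imploding solutions for some power laws.

We prove that the \emph{pressure} can prevent singularities. We say that $P$ is
a \emph{pressure law} if it is a smooth positive function on an interval
$(0,\bar\rho)$, $0<\bar\rho\le\infty$, with $P'>0$ and $P(\rho)\to\infty$ as
$\rho\to\bar\rho$, whose local adiabatic exponent
\[
\gamma(\rho)\ =\ \rho\,P'(\rho)/P(\rho)
\]
is bounded near $0$ and non-decreasing near $\bar\rho$. By a \emph{smooth datum}
we mean a pair $(\rho_0,u_0)$ with $0<\rho_0<\bar\rho$ and
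$(\rho_0-\rho_\star,u_0)\in H^s(\R^2)$, for some $\rho_\star\in(0,\bar\rho)$ and
some integer $s\ge3$. A \emph{classical solution} on $[0,T)$ satisfies
$0<\rho<\bar\rho$ and
\[
(\rho-\rho_\star,u)\in C([0,T);H^s)\ ,\qquad u\in L^2_{loc}([0,T);H^{s+1})\ .
\]
Its energy is, with $P_\star=P(\rho_\star)$,
\[
\cE(t)=\int_{\R^2}\Big(\frac12\rho|u|^2+H(\rho)\Big)\ ,\qquad
H(\rho)=\rho\int_{\rho_\star}^\rho\frac{P(\sigma)-P_\star}{\sigma^2}\,d\sigma\ .
\]
Lebesgue norms are denoted by $\nr{\cdot}{p}$ and the norm of $H^s$ by
$|\cdot|_s$.

\begin{theorem}\label{th1}
Let $\mu>0$, $\lambda+2\mu>0$, and let $P$ be a pressure law such that either
\begin{equation}\label{stiff1}
\bar\rho<\infty\qquad\text{and}\qquad
\int^{\bar\rho}\ln\ln P(\rho)\,d\rho=\infty\ ,
\end{equation}
or
\begin{equation}\label{stiff2}
\bar\rho=\infty\qquad\text{and}\qquad
\lim_{\rho\to\infty}\rho^{-1/2}\ln\ln P(\rho)=\infty\ .
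\end{equation}
Then every smooth datum generates a unique global classical solution of
\eqref{NS}, and $\sup_{t,x}\rho(t,x)<\bar\rho$.
\end{theorem}

\begin{theorem}\label{th2}
Let $\mu>0$, $\lambda+2\mu>0$ and $0<\rho_\star\le1$. There is a constant $C$,
depending only on these three numbers, with the following property. If
$P(\rho)=\rho^\gamma$ and a smooth datum satisfies
\begin{equation}\label{gam}
\rho_0\le1\ ,\qquad C\,\big(1+\sqrt{\cE(0)}\,\big)\le\ln\gamma\ ,\qquad
\nr{\nabla u_0}{2}\le e^{\gamma/C}\ ,
\end{equation}
then it generates a unique global classical solution of \eqref{NS}, and
$\rho\le2$.
\end{theorem}

To describe the long-time behaviour, let $m=\rho u$ and
$X=(\rho-\rho_\star,m)$. Let $\mathbf P$ be the Leray projection and $S(t)$ the
Green kernel of the linearisation of \eqref{NS} at $X=0$. The localisation
assumptions below are those of \cite{Ro}.

\begin{theorem}\label{th3}
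The solutions of Theorems~\ref{th1} and~\ref{th2} satisfy
$\nr{\rho(t)-\rho_\star}{\infty}\to0$ as $t\to\infty$. If moreover
$\rho_0-\rho_\star$, $m_0-\mathbf Pm_0$ and $(1+|\cdot|)\rot m_0$ are
integrable, then $\nr{X(t)}{2}=O(t^{-1/2})$ and
\[
\lim_{t\to\infty}t^{1/2}\,\nr{X(t)-S(t)\star X_0}{2}=0\ ,\qquad
\lim_{t\to\infty}t^{1/2}\,\nr{\mathbf Pm(t)-m^{dip}(t)}{2}=0\ ,
\]
where $m^{dip}$ is the viscous dipole
\[
m^{dip}(t,x)=\sum_{i=1}^2b_i\,\partial_i\Big[\frac{x^\perp}{2\pi|x|^2}
\big(1-e^{-\rho_\star|x|^2/(4\mu t)}\big)\Big]\ ,\qquad
b_i=-\int_{\R^2}x_i\rot m_0\ .
\]
\end{theorem}

\noindent{\bf Remarks:}

\step{1} Theorem~\ref{th1} applies to $P(\rho)=\exp(e^{1/(1-\rho)})$ and to
$P(\rho)=\exp(e^\rho)$. Only the behaviour near $\bar\rho$ matters. For instance
$P$ may coincide with any power law up to any prescribed density.

\step{2} In Theorem~\ref{th2} the energy of a given datum depends on $\gamma$.
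It is bounded uniformly in $\gamma\ge2$ when $\rho_0\equiv1$, and also when
$\rho_\star<1$, since then $H\le C(\rho_\star)(\rho-\rho_\star)^2$ on $(0,1]$.
Each such datum therefore generates a global classical solution for all large
$\gamma$. This is the congestion regime of \cite{LM}. The Mach number need not
be small: where $\rho_0<1$, the sound speed is exponentially small in $\gamma$.

\step{3} Conditions \eqref{stiff1} and \eqref{stiff2} are strong, and we do not
claim that they are necessary. Our results do not cover arbitrarily large data
for a fixed power law, nor for a hard-sphere law with an algebraic singularity.
Theorem~\ref{th3} is limited to the energy norm, whereas \cite{Ro} also treats
other Lebesgue norms and derivatives.

\medskip
Let us explain heuristically where the double logarithm comes from. Suppose that
the density is of order one and that an amount $E$ of energy travels towards
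small scales and high pressures. Multiplying the pressure by $e$ requires a
relative compression $1/\gamma$ and takes at least an acoustic time. During this
time viscosity lowers $\sqrt E$ by a multiple of $1/\gamma$. The total loss is
thus proportional to the increment of $\ln\rho$, which stops only small flows.

Now look at what the concentration leaves behind. Fluid that has been brought to
the pressure $e^n$ either is still compressed at the end, and then retains
potential energy, or has expanded again. Since the energy is finite, for most $n$
the first option accounts for an energy $O(1/n)$ only. So the pressure of nearly
all this fluid must fall by a power of $n$. This is an expansion of order
$(\ln n)/\gamma$, and it multiplies the viscous loss by $\ln n=\ln\ln P$.

Turning this observation into an estimate is the main point of the paper. The
tools are classical: the relative energy (see \cite{FJN}), Lions' estimate of the
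pressure by an inverse divergence together with its commutator structure
\cite{Li}, a form of Widman's hole-filling argument \cite{Wid}, and Hoff's
estimates for the effective viscous flux \cite{Ho}.

The first section shows that little energy reaches high pressures. The second
deduces a bound on the density and proves Theorems~\ref{th1} and~\ref{th2}. The
last one proves Theorem~\ref{th3}.

We take for granted the local theory \cite{MN,Ka}: a smooth datum generates a
unique classical solution, for a time bounded from below in terms of its $H^s$
norm and of a compact subset of $(0,\bar\rho)$ containing the values of
$\rho_0$. The maximal interval of existence is denoted by $[0,T^*)$. We write
$A\lesssim B$ for $A\le CB$. Up to the end of Subsection~\ref{ss:bar}, the
constants $C$ and $c$ depend \emph{only on $\mu$ and $\lambda$}.

\section{Energy at high pressure}

\subsection{Basic identities}

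We write $\dot f=\partial_tf+u\cdot\nabla f$ and
\[
D=\dv u\ ,\qquad\omega=\rot u\ ,\qquad q=P(\rho)-P_\star\ ,\qquad F=\nu D-q\ .
\]
System \eqref{NS} then reads
\begin{equation}\label{flux}
\nu\,(\ln\rho)^{\displaystyle\cdot}+q=-F\ ,\qquad
\rho\dot u=\nabla F+\mu\nabla^\perp\omega\ .
\end{equation}
The Calder\'on--Zygmund inequality gives, for $p=2,3,4$,
\begin{equation}\label{CZ}
\nr{\nabla F}{p}+\nr{\nabla\omega}{p}\lesssim\nr{\rho\dot u}{p}\ ,\qquad
\nr{\nabla u}{p}\lesssim\nr Fp+\nr\omega p+\nr qp\ .
\end{equation}
If $f$ is locally Lipschitz and $f(\rho_\star)=0$, mass conservation yields
\begin{equation}\label{ren}
\frac d{dt}\int B_f(\rho)=-\int f(\rho)D\ ,\qquad
B_f(\rho)=\rho\int_{\rho_\star}^\rho\frac{f(\sigma)}{\sigma^2}\,d\sigma
=\int_{\rho_\star}^\rho\Big(\frac\rho\sigma-1\Big)f'(\sigma)\,d\sigma\ .
\end{equation}
In particular $H=B_q$, and $\cE'+\nu\nr D2^2+\mu\nr\omega2^2=0$. We set
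\[
E_0\ =\ 1+2\,\cE(0)/\min(1,\mu,\nu)\ ,
\]
so that both $\cE(t)$ and $\int_0^{T^*}\nr{\nabla u}2^2$ are at most $E_0/2$.

For $a\ge P_\star$, the potential energy above the pressure $a$ is
\[
H_a=B_{(P-a)_+}\ .
\]
It is non-increasing in $a$, and $0\le H_a\le H$. If $P_\star\le a\le b$,
$\Gamma\ge1$ and $\gamma\le\Gamma$ on $\{P\le b\}$, then
\begin{equation}\label{low}
(\min(P,b)-P_\star)^2\le2\Gamma b\,H\ ,\qquad
(\min(P,b)-a)_+^2\le2\Gamma b\,H_a\ .
\end{equation}
Indeed, by monotonicity we may assume $P(\rho)\le b$. For $\sigma$ between
$\rho_\star$ and $\rho$, and $r=\min(\rho/\sigma,\sigma/\rho)$, we have
$|\rho/\sigma-1|\ge(1-r^\Gamma)/\Gamma\ge|P(\rho)-P(\sigma)|/(\Gamma b)$, and we
insert this in \eqref{ren}.

In the other direction, if $a=P(\varrho)\ge P_\star$ with $\varrho\ge1/2$, and if
$\gamma\ge1/h$ on $\{P\ge a\}$, then
\begin{equation}\label{up}
H_a(\rho)\le2h\,(P(\rho)-a)_+\qquad\text{for }\rho\le1\ .
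\end{equation}
This holds because
$\rho/\sigma-1\le2\ln(\rho/\sigma)\le2h\ln(P(\rho)/P(\sigma))$ for
$\varrho\le\sigma\le\rho\le1$, and $\int_a^P\ln(P/p)\,dp\le P-a$.

Finally, for $R>0$, the pair
\begin{equation}\label{scal}
\big(\,R^{-1}\rho(t,x/\sqrt R)\,,\ \sqrt R\,u(t,x/\sqrt R)\,\big)
\end{equation}
solves \eqref{NS} with the same viscosities and the law $P(R\,\cdot)$. The values
of $P$, $\gamma$ and $H$ are unchanged, while $\cE$ and $\nr{\nabla u}2^2$ are
multiplied by $R$. This will allow us to work with $\rho\le1$.

\subsection{Short time intervals}

Fix an interval $I=[T-\tau,T]\subset[0,T^*)$ on which $\rho\le1$, and set
\begin{equation}\label{beta}
\beta\ =\ \int_{T-\tau}^{T-\tau/e}\nr{\nabla u}2^2\,dt\ +\
\frac1\tau\Big(\int_I\nr{\nabla u}2\,dt\Big)^2\ \le\ E_0\ .
\end{equation}
Dissipation occurring very close to $T$ hardly contributes to $\beta$. Our aim is
nevertheless to bound the dissipation on the whole of $I$ in terms of $\beta$.

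Let $\Phi_t$ be the flow of $u$. For $a>P_\star$, let $\Sigma_a$ be the open set
of those $\xi\in\R^2$ such that $P(\rho(t,\Phi_t(\xi)))>a$ for some $t\in I$. The
first proposition expresses the alternative described in the introduction.

\begin{proposition}\label{mass}
If $a>a'>P_\star$ and $\gamma\le1/h$ on $\{P\le a\}$, then
\[
\int_{\Sigma_a}\rho_0\ \le\ \big|\{P(\rho(T))>a'\}\big|\ +\
\frac{\tau\beta}{h^2\ln^2(a/a')}\ .
\]
\end{proposition}

\begin{proof}
The flow carries the measure $\rho_0\,d\xi$ to $\rho\,dx\le dx$. So the first term
bounds the mass of the particles whose pressure at time $T$ exceeds $a'$. Along
any other trajectory issued from $\Sigma_a$, $\ln\rho$ falls by at least
$h\ln(a/a')$ during $I$. Hence $\int_I|D(t,\Phi_t(\xi))|\,dt\ge h\ln(a/a')$ there.
By Minkowski's inequality, the norm of this integral in $L^2(\rho_0\,d\xi)$ is at
most $\int_I\nr D2\,dt\le\sqrt{\tau\beta}$. Chebyshev's inequality concludes the
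proof.
\end{proof}

\begin{proposition}\label{cacc}
Let $a=P(\varrho)>P_\star$ with $\varrho\ge1/2$, and assume $\gamma\ge1/h\ge1$ on
$\{P\ge a\}$. Let $M>0$ be such that $\int_{\Sigma_a}\rho_0\le M\tau$, and set
\[
y=hM+\sqrt{M\beta}+\sqrt{E_0\beta}\ ,\qquad
\Pi=\sup_I\,\nr{\min(P(\rho),a)-P_\star}2\ .
\]
Then
\begin{equation}\label{eq:cacc}
\int_I\nr{\nabla u}2^2\,dt+\int H_a(\rho(T))\ \lesssim\
y^2+(a\tau+h)\,y+\Pi\sqrt{\tau\beta}\ .
\end{equation}
\end{proposition}

\begin{proof}
If $\beta=0$ the fluid is at equilibrium on $I$, so assume $\beta>0$. Let
$J=\int_I\int(P-a)_+$. Since $1-1/e>1/2$, there is $t_1\in[T-\tau,T-\tau/e]$ such
that
\[
\nr{\nabla u(t_1)}2^2\le4\beta/\tau\ ,\qquad\int(P-a)_+(t_1)\le4J/\tau\ .
\]
Let $U$ be the mollification of $u(t_1)$ at the scale $y\sqrt{\tau/\beta}$. Then
\begin{equation}\label{U}
\nr{u(t_1)-U}2\lesssim y\ ,\qquad\nr{\nabla U}2\lesssim\sqrt{\beta/\tau}\ ,\qquad
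\nr{\nabla U}\infty\lesssim\beta/(\tau y)\ .
\end{equation}
The field $v=u-U$ satisfies
\begin{equation}\label{v}
\rho\dot v=\nabla F+\mu\nabla^\perp\omega-\rho\,(u\cdot\nabla)U\ .
\end{equation}
We shall bound
\[
V\ =\ \sup_I\int\Big(\frac12\rho|v|^2+H_a(\rho)\Big)+\int_I\nr{\nabla u}2^2\,dt\ .
\]

\step{1} Multiply \eqref{v} by $v$, write $q=(\min(P,a)-P_\star)+(P-a)_+$ and use
\eqref{ren}. This gives
\begin{multline*}
\frac d{dt}\int\Big(\frac12\rho|v|^2+H_a\Big)+\nu\nr D2^2+\mu\nr\omega2^2
=\int(\nu D\dv U+\mu\,\omega\rot U)\\
+\int(\min(P,a)-P_\star)\dv v-\int(P-a)_+\dv U-\int\rho\,v\cdot(u\cdot\nabla)U\ .
\end{multline*}
We integrate forwards and backwards from $t_1$. The dissipation met in the
backward integration is $O(\beta)$. By \eqref{up} and \eqref{U}, the
differentiated quantity is $O(y^2+hJ/\tau)$ at time $t_1$. Using \eqref{U} again
and $\int_I\nr{\nabla u}2\le\sqrt{\tau\beta}$, we get
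\begin{equation}\label{V}
V\ \lesssim\ y^2+\beta+\Pi\sqrt{\tau\beta}+\Big(h+\frac\beta y\Big)\frac J\tau
+\frac\beta y\sqrt{E_0V}\ .
\end{equation}

\step{2} To bound $J$ we use a test function attached to the particles of
$\Sigma_a$. Let $\zeta(t)=\rho(t)\,\mathbf 1_{\Phi_t(\Sigma_a)}$. On $I$ we have
\[
\partial_t\zeta+\dv(\zeta u)=0\ ,\quad0\le\zeta\le1\ ,\quad\int\zeta\le M\tau\ ,
\quad\zeta\ge\frac12\ \text{ on }\{P>a\}\ .
\]
Let $\ell=2\sqrt{M\tau}$, $\mathcal K=-\nabla(\ell^{-2}-\triangle)^{-1}$ and
$w=\mathcal K\zeta$. Then $\rot w=0$ and $\dv w=\zeta-G\star\zeta$, where $G$ is
the kernel of $(1-\ell^2\triangle)^{-1}$. This kernel is positive, has integral
one, and satisfies $\nr G2^2=1/(4\pi\ell^2)$. Hence $0\le G\star\zeta\le1/4$, and
$\dv w$ is integrable with zero mean. Since $P>0$, it follows that
\begin{equation}\label{pos}
\int q\dv w=\int P\,(\zeta-G\star\zeta)\ \ge\ \frac14\int(P-a)_+-aM\tau\ .
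\end{equation}
Plancherel's theorem gives $\nr w2\le M\tau$ and $\nr{\dv w}2\le\sqrt{M\tau}$.

Next, $\dot w=\sum_j[u_j,\partial_j\mathcal K]\zeta$. The theorem of Coifman,
Rochberg and Weiss \cite{CRW,Gr} states that the commutator of a
Calder\'on--Zygmund operator with a function $f$ is bounded on $L^2$, with norm
$O(\nr f{BMO})$. The operator $\partial_j\mathcal K$ is a dilate of a fixed
Calder\'on--Zygmund operator, so the constant is independent of $\ell$. As
$\nr u{BMO}\lesssim\nr{\nabla u}2$ in the plane,
\[
\nr{\dot w}2\ \lesssim\ \sqrt{M\tau}\ \nr{\nabla u}2\ .
\]
Since $w\in C(I;H^1)\cap C^1(I;L^2)$, we may test \eqref{v} against $w$:
\[
\int q\dv w=\frac d{dt}\int\rho\,v\cdot w+\nu\int D\dv w
+\int\rho\,w\cdot(u\cdot\nabla)U-\int\rho\,v\cdot\dot w\ .
\]
Integrating over $I$ and using \eqref{pos} and \eqref{U}, we obtain
\begin{equation}\label{J}
\frac J\tau\ \lesssim\ M\Big(a\tau+\sqrt V+\frac{\beta\sqrt{E_0}}y\Big)
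+\sqrt{M\beta}\,\big(1+\sqrt V\big)\ .
\end{equation}

\step{3} The definition of $y$, together with $E_0\ge\max(1,\beta)$, gives
\[
\Big(h+\frac\beta y\Big)M\le2y\ ,\quad\frac{\beta\sqrt{E_0}}y\le y\ ,\quad
\Big(h+\frac\beta y\Big)\sqrt{M\beta}\le hy+\beta\ ,\quad\beta\le\min(y,y^2)\ .
\]
Inserting \eqref{J} in \eqref{V} therefore yields
$V\lesssim y^2+(a\tau+h)y+\Pi\sqrt{\tau\beta}+y\sqrt V$, which implies
\eqref{eq:cacc}.
\end{proof}

\subsection{Summation over pressure levels}

Fix $t_0>0$ and $0<T_0\le T^*$ such that $\rho\le1$ on $[0,T_0)$. For real $k$
with $e^k$ in the range of $P$, write
\[
\varrho_k=P^{-1}(e^k)\ ,\qquad\gamma_k=\gamma(\varrho_k)\ .
\]
Below, $n_\sharp$ is a sufficiently large number depending only on $\mu$ and
$\lambda$. It is used without further comment to absorb constants.

\begin{definition}
An integer $n$ is a \emph{high level} if
\begin{align}
&n\ge n_\sharp\ ,\qquad E_0\le n^{1/200}\ ,\qquad
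1/\rho_\star+1/H(\rho_\star/2)\le e^{n^2}\ ;\label{L1}\\
&\varrho_{n/2}\ge\max(1/2,\rho_\star)\ ,\qquad
\gamma(\sigma)=\sup\nolimits_{(0,\sigma]}\gamma\ \text{ for all }
\sigma\ge\varrho_{n/2}\ ;\label{L2}\\
&t_0\ge e^{-n}\ ,\qquad P(\rho)\le e^n\ \text{ and }\ \nr{\nabla u}2\le e^n
\ \text{ on }[0,t_0]\cap[0,T^*)\ .\label{L3}
\end{align}
It is a \emph{regular level} if moreover $\varrho_{3n}\le1$ and
$\gamma_{3n}\le n^{1+1/200}$.
\end{definition}

Any integer above a high level is a high level. At a regular level
$\gamma_n\ge n/2$, because
$n/2=\int_{\varrho_{n/2}}^{\varrho_n}\gamma\,d\sigma/\sigma\le\gamma_n\ln2$.

For a high level $n$ we define
\[
\cD(n)=\sup_{t_0\le T<T_0}\int_{T-e^{-n}}^T\nr{\nabla u}2^2\,dt\ ,\qquad
Z(n)=\cD(n)+\sup_{0\le T<T_0}\int H_{e^n}(\rho(T))\ ,
\]
an empty supremum being zero. Both quantities are non-increasing in $n$ and at
most $E_0$. By \eqref{L3}, times $T\le t_0$ do not contribute to the last
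supremum.

Given $T\in[t_0,T_0)$ and an integer $k\ge n$, let
$\Delta_k=\int_{T-e^{-k}}^T\nr{\nabla u}2^2$, and let $\beta_k$ be the number
\eqref{beta} for $\tau=e^{-k}$. Cutting the interval at the times $T-e^{-l}$ and
applying the Cauchy--Schwarz inequality twice, we find
\begin{equation}\label{sumb}
\beta_k\lesssim\sum_{l\ge k}e^{-(l-k)/2}(\Delta_l-\Delta_{l+1})\ ,\qquad
\text{hence}\qquad\sum_{k\ge n}\beta_k\lesssim\cD(n)\ .
\end{equation}

The following proposition contains the logarithmic gain.

\begin{proposition}\label{block}
Let $n$ be a regular level and let $\max(Z(n),n^{-5/2})\le E\le E_0$. For every
$T\in[t_0,T_0)$ there are at least $n/2$ integers $k\in[2n,3n]$ such that
\begin{equation}\label{eq:block}
\Delta_k+\int H_{e^k}(\rho(T))\ \le\
C\Big(\frac{\gamma_{3n}\,\beta_k}{\ln n}\Big)^2+E\,n^{-1/15}\ .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Gamma=\gamma_{3n}$. For $2n\le k\le3n$ set
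\[
a_k=\sqrt E\,n^{-1/8}e^k\ ,\qquad a_k'=n^{-1/8}a_k\ ,
\]
so that $e^{3n/2}\le a'_k\le a_k\le e^k$.

\step{1} We first select $k$. At each point, the sum of those $a'_k$ that lie
below $P(\rho(T))$ is at most twice the largest of them. By \eqref{low} this sum
is $O(\Gamma H_{e^n})$. Hence $\sum_ka'_k\,|\{P(\rho(T))>a_k'\}|\lesssim\Gamma E$.
In view of \eqref{sumb}, at least $n/2$ values of $k$ satisfy both
\begin{equation}\label{good}
|\{P(\rho(T))>a_k'\}|\lesssim\frac{\Gamma E}{n\,a'_k}\ ,\qquad
\beta_k\lesssim\frac En\ .
\end{equation}

\step{2} Fix such a $k$. Take $\tau=e^{-k}$, $a=a_k$, $\beta=\beta_k$ and
\[
h=1/\gamma(P^{-1}(a))\ ,\qquad j=\tfrac18\ln n\ge1\ ,\qquad z=\beta/(jh)\ .
\]
Then $1/\Gamma\le h\le2/n$. By \eqref{L2}, $\gamma\le1/h$ on $\{P\le a\}$ and
$\gamma\ge1/h$ on $\{P\ge a\}$. Proposition~\ref{mass} and \eqref{good} allow us
to apply Proposition~\ref{cacc} with
\[
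M=M_0+\beta/(jh)^2\ ,\qquad M_0=C\,\Gamma\sqrt E\,n^{-3/4}\ .
\]
Since $\sqrt{M_0\beta}\le z+jhM_0$, we have
\[
y\ \lesssim\ z+jhM_0+\sqrt{E_0E/n}\ \lesssim\ z+\sqrt E\,n^{-2/5}\ .
\]
Since $a\tau=\sqrt E\,n^{-1/8}$ and $h\le2\sqrt E\,n^{1/4}$, it follows that
\[
y^2+a\tau y\lesssim z^2+E\,n^{-1/4}\ ,\qquad
hy\lesssim\beta+E\,n^{-3/20}\lesssim E\,n^{-3/20}\ .
\]
To bound $\Pi$, write
$\min(P,a)-P_\star=(\min(P,e^n)-P_\star)+(\min(P,a)-e^n)_+$. Then \eqref{low}
gives $\Pi^2\lesssim\Gamma e^nE_0+aE/h\lesssim aE/h$. By Young's inequality,
\[
\Pi\sqrt{\tau\beta}\ \lesssim\ \big(E^{3/2}n^{-1/8}jz\big)^{1/2}\ \lesssim\
z^2+E\,n^{-1/12}j^{2/3}\ .
\]
As $H_{e^k}\le H_a$ and $z\le8\Gamma\beta/\ln n$, estimate \eqref{eq:block}
follows from \eqref{eq:cacc}.
\end{proof}

\begin{corollary}\label{decr}
Let $n$ be a regular level.
\begin{enumerate}
\item Either $\cD(4n)\le n^{-1/20}$, or
$\sqrt{\cD(4n)}\le\sqrt{\cD(n)}-c\,n\ln n/\gamma_{3n}$.
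\item If $\cD(n)\le n^{-1/30}$, then
$Z(4n)\le n^{-1/50}\max(Z(n),n^{-5/2})$.
\end{enumerate}
\end{corollary}

\begin{proof}
1. Consider any $T$ such that $\Delta_{4n}>n^{-1/20}$, and apply
Proposition~\ref{block} with $E=E_0$. The last term of \eqref{eq:block} is at
most $\Delta_k/2$. So $\beta_k/\sqrt{\Delta_k}\ge c\ln n/\gamma_{3n}$ for at least
$n/2$ values of $k$. For $l\ge k$ we have
$(\Delta_l-\Delta_{l+1})/\sqrt{\Delta_k}\le2(\sqrt{\Delta_l}-\sqrt{\Delta_{l+1}})$.
Hence, by \eqref{sumb},
\[
\frac{n\ln n}{\gamma_{3n}}\ \lesssim\ \sum_{k=2n}^{3n}
\frac{\beta_k}{\sqrt{\Delta_k}}\ \lesssim\
\sqrt{\Delta_{2n}}-\sqrt{\Delta_{4n}}+e^{-n/2}\sqrt{E_0}\ .
\]
The left-hand side is at least $n^{-1/200}$ and absorbs the last term. We bound
$\Delta_{2n}$ by $\cD(n)$ and take the supremum over such $T$.

2. Apply Proposition~\ref{block} with $E=\max(Z(n),n^{-5/2})$. By \eqref{sumb},
one of the integers it provides satisfies $\beta_k\lesssim\cD(n)/n$. For this
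integer,
\[
(\gamma_{3n}\beta_k)^2\ \lesssim\ n^{1/100}\,\cD(n)^2\ \le\ n^{-7/300}E\ .
\]
Since $T$ is arbitrary and $7/300>1/50$, the claim follows.
\end{proof}

\section{Global existence}

We shall use Hoff's two energy estimates \cite{Ho}. Let
\[
W=\int\Big(\frac{F^2}{2\nu}+\frac{\mu\,\omega^2}2\Big)\ .
\]
Multiply the momentum equation in \eqref{flux} by $\dot u$, and use
$\dv\dot u=\dot D+D^2-2\det\nabla u$, $\rot\dot u=\dot\omega+\omega D$ and
$\nu\dot D=\dot F-\gamma PD$. This gives
\begin{equation}\label{H1}
W'+\acc^2=\int\Big(\frac{F^2}{2\nu}-\frac{\mu\,\omega^2}2\Big)D
+\frac1\nu\int\gamma P\,FD-\int F\,(D^2-2\det\nabla u)\ .
\end{equation}
Next write $\rho\dot u_i=\partial_j\mathsf S_{ij}$, with
$\mathsf S_{ij}=\mu\,\partial_ju_i+((\mu+\lambda)D-q)\delta_{ij}$. Then
$\rho\ddot u_i=\partial_j(\dot{\mathsf S}_{ij}+D\,\mathsf S_{ij}
-\mathsf S_{ik}\partial_ku_j)$. Multiplying by $\dot u_i$, we get
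\begin{equation}\label{H2}
\frac d{dt}\acc^2+c\,\nr{\nabla\dot u}2^2\ \lesssim\ \nr{\nabla u}4^4
+\nr{(|q|+\gamma P)\nabla u}2^2\ .
\end{equation}
Finally, the set $\{\rho<\rho_\star/2\}$ has measure at most
$E_0/H(\rho_\star/2)$. Applying H\"older's inequality on this set, and then
$\nr f4^2\lesssim\nr f2\nr{\nabla f}2$, we obtain
\begin{equation}\label{Po}
\nr{\dot u}2^2\ \lesssim\ \frac1{\rho_\star}\acc^2
+\frac{E_0}{H(\rho_\star/2)}\,\nr{\nabla\dot u}2^2\ .
\end{equation}

\subsection{Bounds on the density}\label{ss:bar}

We first show that smallness of $Z$ implies a point-wise bound. The same
computation handles short times.

\begin{proposition}\label{point}
Let $n$ satisfy \eqref{L1}, \eqref{L2}, $\varrho_{16n}\le1$ and
$\gamma_{16n}\le n^{11/10}$.
\begin{enumerate}
\item If $P(\rho_0)\le e^n$ and $\nr{\nabla u_0}2\le e^n$, then $16n$ is a high
level for the choice $t_0=e^{-4n}$.
\item If $n$ is a high level and $Z(n)\le n^{-9/4}$, then $P(\rho)<e^{16n}$ on
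$[0,T_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a=e^n$ and $\Gamma=n^{11/10}$. Consider $T_1\in(0,T^*)$ such that
$P(\rho)\le a^{16}$ on $[0,T_1]$, with $T_1\le a^{-4}$ in the first case and
$T_1<T_0$ in the second. On $[0,T_1]$ we have $\rho\le1$ and $\gamma\le\Gamma$. We
shall show that the value $a^{16}$ is not attained at time $T_1$. By continuity,
this gives the bounds on the pressure.

\step{1} Split $q=q_\flat+q_\sharp$ with $q_\sharp=(P-2a)_+$. By \eqref{low},
\begin{equation}\label{qq}
\nr{q_\flat}\infty\le2a\ ,\qquad\nr{q_\flat}2\le a\ ,\qquad
q_\sharp\le2\Gamma H_a\ .
\end{equation}
Where $P\le2a$ we have $P|FD|\lesssim a(F^2+q_\flat^2)$, and elsewhere $P\le2q$.
By \eqref{CZ}, the right-hand side of \eqref{H1} is therefore at most
\[
C\,\Gamma\big(\nr F3^3+\nr\omega3^3+\nr{q_\sharp}3^3+aW+a^3\big)\ .
\]
Let $B=B_f$ with $f=q_\sharp^2$. Then $0\le B\le q_\sharp^2$, because
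$1/2\le\rho\le1$ where $q_\sharp>0$. Since $\nu D=F+q$, identity \eqref{ren} gives
\[
\frac d{dt}\int B+\frac1{2\nu}\nr{q_\sharp}3^3\ \lesssim\ \nr F3^3\ .
\]
The Gagliardo--Nirenberg inequality and \eqref{CZ} give
$\nr F3^3+\nr\omega3^3\lesssim W\acc$. So, for a suitable constant $C_1$, the
function $Y=a^3+W+C_1\Gamma\int B$ satisfies
\begin{equation}\label{Ric}
Y'+\tfrac12\acc^2+\Gamma\nr{q_\sharp}3^3\ \le\ C\,(\Gamma^2W^2+\Gamma a^3)\ .
\end{equation}

\step{2} Let $t_-=(T_1-1)_+$ and $I=[t_-,T_1]$. We claim that
\begin{equation}\label{poly}
\sup_{[0,T_1]}W\lesssim a^4\ ,\qquad\int_I\acc^2\,dt\le a^8\ .
\end{equation}
In the first case $Y(0)\lesssim a^3$, $Y'\lesssim\Gamma^2Y^2$ and $T_1\le a^{-4}$.
Thus $Y\lesssim a^3$, and \eqref{poly} follows from \eqref{Ric}.

In the second case we start from
\[
W\lesssim\nr{\nabla u}2^2+a^2+\nr{q_\sharp}2^2\ ,\qquad
Y\lesssim\nr{\nabla u}2^2+a^3+\Gamma\nr{q_\sharp}2^2\ .
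\]
Multiplying these by $W$ and $Y$ respectively and using Young's inequality, we get
\[
\Gamma^2W^2+Y^2\ \lesssim\ \Gamma^2(\nr{\nabla u}2^2+a^3)\,Y
+\Gamma^2\nr{q_\sharp}2^4\ .
\]
By \eqref{qq},
$\nr{q_\sharp}2^4\le\nr{q_\sharp}1\nr{q_\sharp}3^3\le2\Gamma Z(n)\nr{q_\sharp}3^3$.
Since $\Gamma^2Z(n)\le n^{-1/20}$, this term is absorbed in \eqref{Ric}, which
becomes
\begin{equation}\label{Ric2}
Y'+Y^2+\tfrac12\acc^2\le A\,Y\ ,\qquad A=C\,\Gamma^2(\nr{\nabla u}2^2+a^3)\ .
\end{equation}
For $t_0\le T\le T_1$, the integral of $A$ over $[T-a^{-4},T]$ is at most one.
Since $(1/Y)'\ge1-A/Y$, we find $Y(T)\le e\,a^4$. For $T\le t_0$, \eqref{L3} gives
$Y(T)\lesssim a^3$. Integrating \eqref{Ric2} over $I$ completes the proof of
\eqref{poly}.

\step{3} By \eqref{low}, $\nr q2^2\le2\Gamma a^{16}E_0$. With \eqref{poly} this
gives $\nr{\nabla u}2\le a^{16}$, as required in the first statement. Moreover
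$\nr{\nabla u}4^4\lesssim W\acc^2+\nr q4^4$, so the integral over $I$ of the
right-hand side of \eqref{H2} is at most $e^{Cn}$. Multiply \eqref{H2} by
$t-t_-$, integrate, and use \eqref{CZ}, \eqref{Po} and \eqref{L1}. This yields the
crude bound
\[
\int_I(t-t_-)\,\nr{\nabla F}4^2\,dt\ \le\ e^{2n^2}\ .
\]
Cutting frequencies at $e^{2\Lambda}$, as in \cite{BG}, we have for any
$\Lambda\ge1$
\[
\nr F\infty\lesssim\sqrt\Lambda\ |F|_1+e^{-\Lambda}\nr{\nabla F}4\ .
\]
Choose $\Lambda=n^2-\ln(t-t_-)$, so that $\sqrt\Lambda$ is $O(n)$ in $L^6(I)$. By
\eqref{poly}, $|F|_1$ is $O(a^4)$ in $L^2(I)$. Hence
\begin{equation}\label{Finf}
\nr F{L^{3/2}(I;L^\infty)}\le a^5\ .
\end{equation}

\step{4} Suppose that a particle has the pressure $a^{16}$ at time $T_1$. Let
$\tau\le\min(1,T_1)$ be maximal such that its pressure is at least $a^{16}/e$ on
$[T_1-\tau,T_1]$. Let $\theta\ge0$ be the increment of $\ln\rho$ along its
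trajectory on this interval. By \eqref{flux} and \eqref{Finf},
\[
\nu\,\theta+\tfrac14\,\tau a^{16}\ \le\ \tau^{1/3}a^5\ .
\]
Thus $\tau^{1/3}\le2a^{-11/2}$ and $\nu\theta\le2a^{-1/2}$. In particular
$\tau<1$. As $P(\rho_0)\le a$, the pressure of the particle equals $a^{16}/e$ at
time $T_1-\tau$. This forces $\theta\ge1/\Gamma$, a contradiction.
\end{proof}

We can now state the estimate from which both existence theorems follow. Let
$K=4^{129}$.

\begin{proposition}\label{barrier}
There is a constant $C_\sharp$, depending only on $\mu$ and $\lambda$, with the
following property. Let $n_0$ be a high level for some $t_0>0$. Let $N\ge Kn_0$ be
a real number such that $\varrho_N<1$ and
\begin{equation}\label{crit}
\int_{\varrho_{Kn_0}}^{\varrho_N}\ln\ln P(\sigma)\,\frac{d\sigma}\sigma\ \ge\
C_\sharp\sqrt{E_0}\ .
\end{equation}
Then $\rho\le\varrho_N$ on $[0,T^*)$.
\end{proposition}

\begin{proof}
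By \eqref{L3}, $\rho_0\le\varrho_{n_0}<1$. Let $T_0\le T^*$ be maximal such that
$\rho\le1$ on $[0,T_0)$. It is enough to prove $\rho\le\varrho_N$ on $[0,T_0)$,
for then $T_0=T^*$.

Consider the levels $n_i=4^in_0$, $i\ge0$, such that $Kn_i\le N$. Since $\gamma_k$
is non-decreasing for $k\ge n_0$, the integral in \eqref{crit} equals
\[
\int_{Kn_0}^N\frac{\ln k}{\gamma_k}\,dk\ \lesssim\
\sum_i\frac{n_i\ln n_i}{\gamma_{Kn_i}}\ .
\]
Call $i$ good if $\gamma_{Kn_i}\le n_i^{1+1/200}$. The other indices contribute
$O(1)$ to the sum. If $i$ is good, then $n_i,4n_i,\dots,4^{127}n_i$ are regular
levels.

Suppose that $\cD(4n_i)>n_i^{-1/20}$ for every good $i$. The first part of
Corollary~\ref{decr} and the monotonicity of $\cD$ then give
\[
c\sum_{i\text{ good}}\frac{n_i\ln n_i}{\gamma_{3n_i}}\ \le\ \sqrt{\cD(n_0)}\ \le\
\sqrt{E_0}\ .
\]
This contradicts \eqref{crit} when $C_\sharp$ is large.

Hence $\cD(4n_i)\le n_i^{-1/20}$ for some good $i$. Since
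$n_i^{-1/20}\le(Kn_i)^{-1/30}$, the second part of Corollary~\ref{decr} applies at
the $126$ levels $4n_i,\dots,4^{126}n_i$. Starting from
$Z(4n_i)\le n_i^{1/200}$, it gives, for $n=4^{127}n_i$,
\[
Z(n)\ \le\ \max\big(n_i^{1/200-126/50},\,n_i^{-5/2}\big)\ \le\ n^{-9/4}\ .
\]
As $16n=Kn_i\le N$, the second part of Proposition~\ref{point} applies. It yields
$P(\rho)<e^N$ on $[0,T_0)$.
\end{proof}

\subsection{Continuation}

From now on, constants may depend on $P$ and on the solution, but not on time. The
next result is of a well-known type \cite{De,SZ,HLX}. We prove it because we need
general pressure laws and bounds that are uniform in time.

\begin{proposition}\label{cont}
Assume that $\rho\le R<\bar\rho$ on $[0,T^*)$. Then $T^*=\infty$ and
$\nr{\rho(t)-\rho_\star}\infty\to0$ as $t\to\infty$. Moreover there is a function
$\cL(t)$, comparable to $W+\cE$, such that
\begin{equation}\label{Lyap}
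\cL'+c\,\big(\acc^2+\nr{\nabla u}2^2\big)\le0\ .
\end{equation}
\end{proposition}

\begin{proof}
The functions $q$ and $\gamma P$ are bounded, and $q^2\lesssim H$ by \eqref{low}.

\step{1} In \eqref{H1} write $\nu FD^2=F^2D+qFD$. The terms containing $F^2D$ or
$\omega^2D$ are $O(\nr{\nabla u}2\sqrt W\acc)$. By \cite{CLMS},
$|\int F\det\nabla u|\lesssim\nr{\nabla F}2\nr{\nabla u}2^2$. What remains is, by
\eqref{ren},
\[
\frac1\nu\int(\gamma P-q)FD=\int(\gamma P-q)D^2+\frac d{dt}\int B_f\ ,\qquad
f=\frac{(\gamma P-q)\,q}\nu\ ,
\]
and $|B_f|\lesssim H$. Since $\nr{\nabla u}2^2\lesssim1+W$, we get
\[
\frac d{dt}\Big(W-\int B_f\Big)+\frac12\acc^2\ \le\ C\,\nr{\nabla u}2^2\,(1+W)\ .
\]
By Gr\"onwall's lemma, $W$ is bounded. Then \eqref{Lyap} holds with
$\cL=W-\int B_f+C_2\,\cE$ and $C_2$ large.

\step{2} The right-hand side of \eqref{H2} is now $O(1+\acc^2)$, and $\acc^2$ is
integrable on $[0,T^*)$. With \eqref{Po}, this shows that $g=\nr{\rho\dot u}4$ is
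square-integrable on time intervals of length at most one, with a uniform bound.
Moreover
\begin{equation}\label{Fi}
\nr F\infty+\nr\omega\infty\ \lesssim\ \min\big(1+g\,,\ \acc^{1/4}g^{1/2}\big)\ .
\end{equation}

Suppose that $T^*<\infty$. By \eqref{flux} and \eqref{Fi}, $\rho$ stays in a
compact subset of $(0,\bar\rho)$. The two equations in \eqref{NS} give
\[
\frac d{dt}\nr{\nabla\rho}4\lesssim\nr{\nabla u}\infty\nr{\nabla\rho}4
+\nr{\nabla^2u}4\ ,\qquad\nr{\nabla^2u}4\lesssim g+\nr{\nabla\rho}4\ .
\]
We combine them with the logarithmic inequality (see \cite{BKM,HL})
\[
\nr{\nabla u}\infty\lesssim1+\nr{\nabla u}2
+(\nr D\infty+\nr\omega\infty)\ln(e+\nr{\nabla^2u}4)\ .
\]
The function $\psi=\ln(e+\nr{\nabla\rho}4)$ then satisfies
$\psi'\lesssim(1+g^2)\psi$. So $\nr{\nabla\rho}4$ is bounded, and
$\nr u\infty+\nr{\nabla u}\infty\lesssim1+g$.

For higher derivatives we use the commutator estimate \cite{KP,KPV}
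\[
\nr{[\partial^\alpha,f_1]f_2}2\lesssim
\nr{\nabla f_1}{p}\nr{f_2}{W^{|\alpha|-1,r}}
+\nr{\nabla f_1}{W^{|\alpha|-1,4}}\nr{f_2}4\ ,
\]
with $(p,r)=(\infty,2)$ or $(4,4)$. Let $\rr=\rho-\rho_\star$ and
$L=\mu\triangle+(\mu+\lambda)\nabla\dv$. The mass equation gives
$\frac d{dt}|\rr|_s\lesssim(1+g)|\rr|_s+|u|_{s+1}$. Apply $\partial^\alpha$,
$|\alpha|\le s-1$, to $\dot u=\rho^{-1}(Lu-\nabla P)$ and multiply by
$-L\partial^\alpha u$. For any $\varepsilon>0$, the convection, pressure and
commutator terms are bounded in $L^2$ by
$\varepsilon|u|_{s+1}+C_\varepsilon(1+g)(|\rr|_s+|u|_s)$. Therefore a quantity
$\mathcal N$ comparable to $|\rr|_s^2+|u|_s^2$ satisfies
$\mathcal N'\lesssim(1+g^2)\mathcal N$. It stays bounded, which contradicts the
local theory. Hence $T^*=\infty$.

\step{3} By \eqref{Fi}, $\int_t^{t+1}\nr F\infty\to0$ as $t\to\infty$. By
\eqref{flux}, $\chi=|\ln(\rho/\rho_\star)|$ satisfies
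$\nu\dot\chi\le-|q|+\nr F\infty$. Given $\varepsilon>0$, there is
$c_\varepsilon>0$ such that $|q|\ge c_\varepsilon$ where $\chi\ge\varepsilon$.
Thus there is $t_\varepsilon$ such that, along any trajectory and on any interval
$[t',t]\subset[t_\varepsilon,\infty)$ where $\chi\ge\varepsilon$,
\[
\chi(t)\le\chi(t')+\varepsilon-c_\varepsilon(t-t')/(2\nu)\ .
\]
Since $\chi(t_\varepsilon)$ is bounded, $\nr{\chi(t)}\infty\le2\varepsilon$ for
all large $t$.
\end{proof}

\subsection{Proofs of Theorems~\ref{th1} and~\ref{th2}}

By Proposition~\ref{cont}, it only remains to check the hypotheses of
Proposition~\ref{barrier} after a rescaling \eqref{scal}. Under \eqref{stiff1} or
\eqref{stiff2}, $\gamma$ is unbounded. Hence
$\gamma(\sigma)=\sup_{(0,\sigma]}\gamma$ for all $\sigma$ close enough to
$\bar\rho$. In both cases we fix any $t_0\in(0,T^*)$.

\step{1} Assume \eqref{stiff1} and rescale with $R=\bar\rho$. Every sufficiently
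large integer $n_0$ is a high level. Once $n_0$ is fixed, \eqref{crit} holds for
$N$ large.

\step{2} Assume \eqref{stiff2} and let $f=\ln\ln P$. There are arbitrarily large
$R$ such that $f(3R/4)\ge f(R/2)+\ln(4K)$, since otherwise
$f(\rho)=O(\ln\rho)$. For such an $R$ set
\[
n_0=2\,\lceil\ln P(R/2)\rceil\ ,\qquad N=\ln P(7R/8)\ ,
\]
and rescale with $R$. Then $\varrho_{n_0/2}\ge1/2$, $\varrho_{Kn_0}\le3/4$ and
$\varrho_N=7/8$. After rescaling, $E_0$, $1/\rho_\star$ and
$\sup_{[0,t_0]}\nr{\nabla u}2^2$ are $O(R)$, while $H(\rho_\star/2)$ and the values
of the pressure on $[0,t_0]$ do not depend on $R$. For $R$ large
$n_0\ge e^{\sqrt R}$, so $n_0$ is a high level. The integral in \eqref{crit} is at
least $f(R/2)\ln(7/6)$, which exceeds $C_\sharp\sqrt{E_0}=O(\sqrt R)$ for $R$
large. This proves Theorem~\ref{th1}.

\step{3} Let $P=\rho^\gamma$ and rescale with $R=2$, so that
$\varrho_k=\frac12e^{k/\gamma}$. Set
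\[
n=\lfloor\gamma/(64K)\rfloor\ ,\qquad n_0=16n\ ,\qquad N=\gamma/2\ .
\]
By \eqref{low}, $1/H(\rho_\star/2)\le8\gamma/P_\star$, which is at most exponential
in $\gamma$. If $C$ is large enough in \eqref{gam}, then $n$ satisfies all the
hypotheses of the first part of Proposition~\ref{point}. So $n_0$ is a high level.
Moreover $\varrho_N=\sqrt e/2<1$, and the integral in \eqref{crit} equals
\[
\frac1\gamma\int_{Kn_0}^{\gamma/2}\ln k\,dk\ \ge\ \frac14\ln\frac\gamma4\ \ge\
C_\sharp\sqrt{E_0}\ .
\]
This proves Theorem~\ref{th2}.\hfill$\Box$

\section{Long-time behaviour}

We now prove Theorem~\ref{th3}. With Proposition~\ref{cont} at hand, the argument
is an adaptation of the Fourier splitting method of Schonbek and Wiegner
\cite{Sc,Wie}. In dimension three, this method was applied in \cite{HHW} to large
compressible flows satisfying a priori bounds.

Proposition~\ref{cont} gives the first assertion. In particular $\rho$ stays in a
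compact subset of $(0,\bar\rho)$. With $c_\star^2=P'(\rho_\star)$, system
\eqref{NS} reads $\partial_t\rr+\dv m=0$ and
\[
\partial_tm+c_\star^2\nabla\rr-\rho_\star^{-1}Lm
=-\dv(\rho u\otimes u)-\nabla(q-c_\star^2\rr)-\rho_\star^{-1}L(\rr\,u)\ .
\]
For frequencies $|\eta|\le1$, the Fourier transform of the right-hand side is
$O(|\eta|\,\cE(t))$. The Green kernel satisfies \cite{Ka,HZ}
\begin{equation}\label{S}
|\widehat S(t,\eta)|\lesssim e^{-c\,t\,|\eta|^2/(1+|\eta|^2)}\ .
\end{equation}
The Fourier transform of $\rot m_0$ is $C^1$ with bounded gradient, and it vanishes
at the origin because $m_0\in L^2$. Hence $\widehat{X_0}$ is bounded.

\step{1} Let $\mathcal I(t)=\int_0^t\cL$ and $0<r\le1$. The difference between $X$
and $(q/c_\star^2,\rho_\star u)$ is $O(\cE)$ in $L^1$. Duhamel's formula thus gives
$|\widehat q|+|\widehat u|\lesssim1+r\,\mathcal I$ for $|\eta|\le r$. For
$|\eta|>r$ we use $q=\nu D-F$. This yields
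\[
\cL\ \lesssim\ \nr q2^2+|u|_1^2\ \lesssim\
r^{-2}\big(\acc^2+\nr{\nabla u}2^2\big)+r^2(1+r^2\mathcal I^2)\ .
\]
By \eqref{Lyap}, $\cL'+\kappa\cL\le C\kappa^2(1+\kappa\,\mathcal I^2)$ for every
small $\kappa>0$.

For $t$ large, take first $\kappa=3/(t\ln t)$ and use $\mathcal I\lesssim t$. Then
$(\cL\ln^3t)'\lesssim1/t$, so $\cL\lesssim\ln^{-2}t$ and
$\mathcal I\lesssim t\ln^{-2}t$. Take next $\kappa=2/t$. Then
$(t^2\cL)'\lesssim1+\mathcal I\ln^{-2}t$, and since $\mathcal I$ is non-decreasing,
\[
\mathcal I'=\cL\ \lesssim\ \frac1t+\frac{\mathcal I}{t\ln^2t}\ .
\]
Gr\"onwall's lemma gives $\mathcal I\lesssim\ln t$. Hence
$\nr X2^2\lesssim\cL\lesssim1/t$.

\step{2} Let $X^{LF}$ and $X^{HF}$ be the parts of $X$ with frequencies
$|\eta|\le1$ and $|\eta|>1$. By \eqref{S}, for $t$ large,
\begin{equation}\label{LF}
\nr{X^{LF}(t)-S(t)\star X_0^{LF}}2\ \lesssim\
\int_0^t\frac{dt'}{(1+t-t')(1+t')}\ \lesssim\ \frac{\ln t}t\ .
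\end{equation}
Let $Q(X)=(c_\star^2\nr\rr2^2+\nr m2^2)/(2\rho_\star)$. Since $\nr\rr\infty\to0$,
\[
\cE=Q(X^{LF})+Q(X^{HF})+o(1/t)\ ,\qquad
\nr{X-(q/c_\star^2,\rho_\star u)}2=o(t^{-1/2})\ .
\]
By \eqref{Lyap} there is $t'\in[t-\sqrt t,t]$ at which
$\acc^2+\nr{\nabla u}2^2\lesssim t^{-3/2}$. Using $q=\nu D-F$ again, we get
$Q(X^{HF}(t'))=o(1/t)$.

The linear energy identity and \eqref{S} show that the time derivative of
$Q(S(t)\star X_0^{LF})$ is $O(t^{-2})$. With \eqref{LF}, this gives
$Q(X^{LF}(t'))-Q(X^{LF}(t))=o(1/t)$. Now $\cE(t)\le\cE(t')$ implies
$Q(X^{HF}(t))=o(1/t)$. As $S(t)\star X_0^{HF}$ decays exponentially, we conclude
that $\nr{X(t)-S(t)\star X_0}2=o(t^{-1/2})$.

\step{3} The divergence-free part of the momentum of $S(t)\star X_0$ is
$e^{t\mu\triangle/\rho_\star}\mathbf Pm_0$. Expand the Fourier transform of
$\rot m_0$ to first order at the origin and use the Biot--Savart law, as in
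\cite{Ro}. The Fourier transform of
$e^{t\mu\triangle/\rho_\star}\mathbf Pm_0-m^{dip}(t)$ is then
$e^{-t\mu|\eta|^2/\rho_\star}$ times a bounded function of $\eta$ that tends to zero
at the origin. By dominated convergence its $L^2$ norm is $o(t^{-1/2})$. This
completes the proof of Theorem~\ref{th3}.\hfill$\Box$

\end{document}
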